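\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem*}{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vect}{\operatorname{Vec}}

\title{Short Relations and a Free-or-Tensor Dichotomy\\ for Composed Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we bound the first relation that can appear when subfactors are composed. If a family of subcategories of a unitary tensor category is not free, we show that a shortest relation has at most six non-invertible letters, and that six occur only in the presence of Fibonacci objects. We deduce that simple subcategories always generate a graph product, apart from one known Fibonacci exception. In particular, an irreducible composition of subfactors with principal graphs $A_n$ and $A_m$, where $n,m\in\{4,6,8,\dots,\infty\}$ are not both $4$, is a tensor product or a free product. For $n\in\{6,8,\dots,\infty\}$, composing $A_3$ with $A_n$ gives exactly three standard invariants.
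\end{abstract}

\section{Introduction}

The standard invariant of a finite index subfactor can be described as a $\lambda$-lattice \cite{Pop95}, as a planar algebra \cite{Jon99}, or as a unitary tensor category with a distinguished algebra object. Standard invariants have been classified up to index $5.25$ \cite{AMP23}. Alongside this classification, the Kuperberg program \cite{MPS10} asks for presentations of planar algebras by generators and relations. Molander \cite{Mol26} recently carried this out for affine $E_7$ in two steps. She showed by an evaluation algorithm that a list of relations is sufficient, and then that the same relations are necessary.

The second step is hard when the principal graph is not known in advance. A planar algebra can agree with a familiar one to a great depth and only then acquire a new relation. For Temperley--Lieb, bounding this depth is the supertransitivity problem. Its counterpart for subfactors with an intermediate subfactor goes back to Bisch and Haagerup.

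\medskip
\noindent\textbf{The Composition Problem:} Given the standard invariants of $N\subset P$ and $P\subset M$, find all possible standard invariants of $N\subset M$.
\medskip

Two answers are always available: the tensor product and the free product of Bisch and Jones \cite{BJ97}. Every other answer comes from imposing relations on the free product. When both inclusions come from finite groups $G$ and $H$, the quotients of $G*H$ give an enormous supply \cite{BH96}, and the first relation can be arbitrarily long. At index $4$, the dihedral groups produce the affine $D$ diagrams in this way.

Much less is known when the pieces do not come from groups. For $A_3$ composed with $A_4$, Bisch and Haagerup found an infinite sequence of candidate principal graphs. Izumi, Morrison, and Penneys \cite{IMP16} excluded the fourth through tenth candidates by checking the consistency of jellyfish relations. Liu \cite{Liu15} proved that only the first three exist, and also settled $A_4$ composed with $A_4$. He and Liu \cite{HL26} have since given a Coxeter-theoretic classification of categories generated by Fibonacci objects. All of this work concerns objects of dimension $\frac{1+\sqrt5}{2}$. To our knowledge, no comparable result was available for general pieces.

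In this paper, we show that long first relations always come from groups. Our results hold at every index and do not assume finite depth.
\begin{enumerate}[label=(\roman*)]
\item A shortest relation among arbitrary subcategories has at most six non-invertible letters (Theorem \ref{thm:short}). If one of two subcategories has no nontrivial invertible objects, then they are free or satisfy a relation of length at most $12$. This bound is sharp (Corollary \ref{cor:twelve}).
\item Call a category simple if it is not pointed and has no proper nontrivial tensor subcategory. Any family of simple subcategories generates a graph product, unless two of them are Fibonacci categories satisfying a braid relation (Theorem \ref{thm:necessary}).
\item If the two pieces of a composed inclusion have distinct simple bimodule categories, not both Fibonacci, then the composition is a tensor product or a free product (Theorem \ref{thm:compose}). If one piece is simple and not Fibonacci, and the other comes from a finite group, then the compositions are described by vertex-transitive graphs (Theorem \ref{thm:group}).
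\end{enumerate}

The main tool is a folding operation. Write a shortest relation around a circle. If a letter is not invertible, we can discard the half of the circle on one side of it and replace that half by the mirror image of the other. The result is again a shortest relation. Opposite letters must have equal dimensions, and two successive folds then force the Fibonacci fusion rule on any relation with six or more non-invertible letters. Liu's theorem handles that remaining case.

The idea of folding is borrowed from Tits' theory of buildings \cite{Tit74}, and the bound in (i) is analogous to the bound on the gonality of Moufang polygons. Graph products come from group theory \cite{Gre90} and have operator algebraic versions \cite{CF17}. Our construction of them inside a tensor product follows Bisch and Jones' construction of the free product. We do not bound the supertransitivity of maximal subfactors, and we do not classify all compositions in which a piece has both invertible and non-invertible nontrivial objects.

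In section \ref{sec:background}, we fix notation and state the results that we quote. Section \ref{sec:short} develops folding and proves the bound on shortest relations. Section \ref{sec:sufficient} gives a presentation and an evaluation algorithm for graph products. Section \ref{sec:necessary} shows that simple subcategories necessarily have this presentation. Section \ref{sec:applications} applies these results to subfactors, fusion categories, and compact quantum groups.

\section{Background}\label{sec:background}

\subsection{Tensor Categories}

A \textbf{tensor category} will mean a rigid $C^*$-tensor category with simple unit $\one$, closed under direct sums and subobjects \cite{NT13}. It may have infinitely many simple objects. We write $xy$ for the tensor product, $\bar x$ for the dual, $d(x)$ for the dimension, and $\langle x,y\rangle=\dim\Hom(x,y)$. A simple object satisfies $d(x)\ge1$, with equality exactly when it is invertible. We use Frobenius reciprocity freely, including the identity $\langle\one,xy\rangle=\langle\one,yx\rangle$.

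A \textbf{subcategory} is always full and closed under direct sums, tensor products, duals, and subobjects. The subcategory generated by $x$ is denoted $\mc C(x)$. Two subcategories \textbf{commute} if $ab\cong ba$ for all simple $a$ in the first and $b$ in the second.

\begin{defn}
A tensor category is \textbf{simple} if it has a non-invertible simple object and its only subcategories are the trivial one and itself.
\end{defn}

The only invertible object of a simple category is $\one$.

\begin{ex}
The even part of the Temperley--Lieb category with principal graph $A_n$ is simple for $n\in\{4,6,8,\dots,\infty\}$, at any index when $n=\infty$. Indeed, the square of each nontrivial simple object contains the generator $f^{(2)}$. Other examples are $\Rep(G)$ for a nonabelian finite simple group or a centerless compact connected simple Lie group $G$.
\end{ex}

A \textbf{Fibonacci object} is a simple object $\rho$ with $\rho^2\cong\one\oplus\rho$. It has dimension $\varphi=\frac{1+\sqrt5}{2}$, and we call $\mc C(\rho)$ a Fibonacci category. Two nonisomorphic Fibonacci objects form a \textbf{braid pair} if $\rho\mu\rho\cong\mu\rho\mu$. We quote two results.

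\begin{prop}[Ostrik \cite{Ost03}]\label{prop:ostrik}
If a tensor category has exactly two simple objects, then the nontrivial one is invertible or Fibonacci.
\end{prop}

\begin{prop}[Liu \cite{Liu15}; see \cite{IMP16} for the categorical formulation]\label{prop:liu}
Let $\rho$ and $\mu$ be Fibonacci objects in a tensor category. Either every alternating word in $\rho$ and $\mu$ is simple, or $(\rho\mu)^k$ contains $\one$ for some $1\le k\le3$.
\end{prop}

The next two lemmas are elementary. The second is a form of Goursat's lemma.

\begin{lem}\label{lem:grading}
Let $T$ be a function from the simple objects of a simple category to a group. Suppose that $T$ is a \textbf{grading}, meaning that $T(c)=T(a)T(b)$ whenever $c\subset ab$. Then $T$ is trivial.
\end{lem}

\begin{proof}
We have $T(\one)=1$ and $T(\bar a)=T(a)^{-1}$. The simple objects sent to $1$ therefore span a subcategory that contains every $\bar aa$. This subcategory is nontrivial, so it is everything.
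\end{proof}

\begin{lem}\label{lem:goursat}
Let $\mc A$ and $\mc A'$ be subcategories and $u$ an object. Suppose that $zu$ and $uz'$ are simple for all simple $z\in\mc A$ and $z'\in\mc A'$. Then the objects $z\in\mc A$ such that $zu\cong uz'$ for some $z'\in\mc A'$ form a subcategory. If $z$ is simple, then so is $z'$.
\end{lem}

\begin{proof}
Closure under sums and products is clear. Decomposing $z$ and $z'$ into simple objects decomposes $zu$ and $uz'$ into simple objects. This gives closure under subobjects and the last claim. For simple $z$ and $z'$, we have $\langle\bar zu,u\bar z'\rangle=\langle uz',zu\rangle$, which gives closure under duals.
\end{proof}

\subsection{Composed Inclusions}\label{sec:composed}

Let $N\subset P$ and $P\subset M$ be irreducible finite index inclusions of $II_1$ factors. Put $X={}_NL^2(P)_P$ and $Y={}_PL^2(M)_M$. The $P$--$P$ bimodules $Q_1=\bar XX$ and $Q_2=Y\bar Y$ are Q-systems. We call $\mc A=\mc C(Q_1)$ and $\mc B=\mc C(Q_2)$ the \textbf{bimodule categories of the pieces}.

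The category $\mc D$ generated by $\mc A$ and $\mc B$, together with the two Q-systems, determines the standard invariant of $N\subset M$. If $M=M_0\subset M_1\subset\cdots$ is the Jones tower, then
\begin{equation}\label{eq:dims}
\dim(N'\cap M_{k-1})=\langle\one,(Q_1Q_2)^k\rangle.
\end{equation}
The cases $\mc D=\mc A\boxtimes\mc B$ and $\mc D=\mc A*\mc B$ give the tensor product and the free product of the two standard invariants. Every tensor category generated by two connected Q-systems arises in this way, since it can be realized by bimodules over a $II_1$ factor \cite{BHP12}.

\subsection{Words and Relations}\label{sec:words}

Fix a tensor category $\mc D$ and a family of subcategories $(\mc A_i)_{i\in I}$. We call the elements of $I$ \textbf{colors}. Fix also a graph $\Gamma$ on $I$, without loops, such that $\mc A_i$ and $\mc A_j$ commute whenever $i$ and $j$ are adjacent. The graph with no edges is always allowed.

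A \textbf{letter} is a color $i$ together with an isomorphism class of nontrivial simple objects of $\mc A_i$. A \textbf{word} $w$ is a finite sequence of letters. We write $|w|$ for its length and also use $w$ for the tensor product of its letters. The word $\bar w$ is obtained by reversing $w$ and dualizing each letter. We write $v\sim w$ if $w$ is obtained from $v$ by repeatedly swapping consecutive letters of adjacent colors. Such words are isomorphic objects.

A word is \textbf{reduced} if, for each $i$, any two letters of color $i$ are separated by a letter whose color is neither $i$ nor adjacent to $i$. We use the following standard facts, which follow directly from the definitions.
\begin{enumerate}[label=(W\arabic*)]
\item Being reduced depends only on the colors. It is preserved by swaps, by duals, and by passing to consecutive subwords.
\item If $v$ and $w$ are reduced but $vw$ is not, then $v\sim v'x$ and $w\sim yw'$ for letters $x,y$ of the same color.
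\item If $x$ and $y$ have the same color, then $xv\sim yw$ if and only if $x=y$ and $v\sim w$.
\end{enumerate}

\begin{defn}
A \textbf{relation} is a nonempty reduced word that contains $\one$. The family $(\mc A_i)$ is \textbf{free} if it has no relations with respect to the graph with no edges.
\end{defn}

\section{Results on Shortest Relations}\label{sec:short}

We keep the notation of section \ref{sec:words}. Let $L$ be the length of a shortest relation, with $L=\infty$ if there is none. Letters are nontrivial, so $L\ge2$. This section is devoted to the following theorem.

\begin{thm}\label{thm:short}
Suppose a shortest relation has a non-invertible letter. Then it has length $2rs$, where $s\ge1$ and $r\in\{1,2,3\}$. It has exactly $2r$ non-invertible letters, and they are equally spaced.

If $r=3$, then $\mc C(\bar xx)$ is a Fibonacci category for each non-invertible letter $x$. In that case there are Fibonacci letters $\rho,\mu$ and a word $g$ of $s-1$ invertible letters such that $(\rho\,g\,\mu\,\bar g)^3$ is also a shortest relation.
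\end{thm}

\subsection{Opposite Letters}

\begin{lem}\label{lem:orth}
Let $v$ and $w$ be reduced words with $|v|+|w|\le L$. If $v\sim w$, then $\langle v,w\rangle=1$. If $v\not\sim w$, then either $\langle v,w\rangle=0$ or $\bar vw$ is a shortest relation.
\end{lem}

\begin{proof}
We use induction on $|v|+|w|$. The claim is clear for two empty words. If $\bar vw$ is reduced and nonempty, then $v\not\sim w$, and the claim follows from the definition of $L$.

Otherwise, (W2) gives $v\sim xv'$ and $w\sim yw'$ with $x$ and $y$ of the same color. Summing over the simple objects $z$ of that color,
\[
\langle v,w\rangle=\sum_z\langle z,\bar xy\rangle\,\langle v',zw'\rangle.
\]
For $z\ne\one$, the word $zw'$ is reduced. Also $v'\not\sim zw'$, because $xv'$ is reduced. Since $|v'|+|zw'|<L$, these terms vanish by induction. The term $z=\one$ equals $1$ if $x=y$ and $v'\sim w'$, and equals $0$ otherwise. Now apply (W3).
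\end{proof}

\begin{lem}\label{lem:rotate}
The dual and the cyclic rotations of a shortest relation are shortest relations.
\end{lem}

\begin{proof}
The claim for duals is clear. Let $xw$ be a shortest relation, where $x$ is a letter. Then $wx$ contains $\one$, so we only need to show that it is reduced. If it is not, then $w\sim w'y$ with $y$ of the same color as $x$. The word $w'$ is nonempty because $xw'y$ is reduced. Decomposing $yx$ writes $wx$ as a sum of words of the form $w'z$ or $w'$. These are reduced, nonempty, and shorter than $L$, so none contains $\one$. This is a contradiction.
\end{proof}

We therefore regard a shortest relation as a cyclic word, with letters $x_p$ indexed by the integers modulo $L$.

\begin{lem}\label{lem:opposite}
Suppose a shortest relation has a non-invertible letter. Then $L=2m$ is even, and every reduced word of length at most $m$ is simple. Moreover, $d(x_p)=d(x_{p+m})$ for all $p$.
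\end{lem}

\begin{proof}
Put $m=\lceil L/2\rceil$. Reduced words of length at most $L/2$ are simple by Lemma \ref{lem:orth}. Suppose that $L$ is odd and that $xw$ is reduced of length $m$. Then $w$ is nonempty, and
\[
\langle xw,xw\rangle=1+\sum_{z\ne\one}\langle z,\bar xx\rangle\,\langle w,zw\rangle.
\]
By Lemma \ref{lem:orth}, a term of the sum can be nonzero only if $\bar wzw$ is a shortest relation. The first and last letters of that word have the same color, which contradicts Lemma \ref{lem:rotate}. Thus all reduced words of length at most $m$ are simple.

Cut the cyclic relation into arcs of lengths $m$ and $L-m$. Both are simple and their product contains $\one$, so they are dual and have equal dimensions. Let $D=\prod_pd(x_p)$, which is greater than $1$. Multiplying over all $L$ cuts gives $D^m=D^{L-m}$, so $L=2m$. Every arc of length $m$ then has dimension $\sqrt D$. Comparing two consecutive arcs gives $d(x_p)=d(x_{p+m})$.
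\end{proof}

\subsection{Folding}

From now until the proof of Theorem \ref{thm:short}, we assume that $L=2m$.

\begin{lem}\label{lem:fold}
Let $x_0\,u\,x_m\,v$ be a shortest relation with $|u|=|v|=m-1$. For every nontrivial simple object $z$ of $\mc C(\bar x_0x_0)$, there is a letter $z'$ of the same color as $x_m$ such that
\[
z\,u\,\bar z'\,\bar u
\]
is a shortest relation. Here $z$ is given the color of $x_0$.
\end{lem}

\begin{proof}
Cutting the relation in half at two consecutive places gives
\[
x_0u\cong\bar v\,\bar x_m\qquad\text{and}\qquad ux_m\cong\bar x_0\,\bar v.
\]
Combining these isomorphisms, we obtain
\begin{equation}\label{eq:pass}
\bar x_0x_0\,u\;\cong\;\bar x_0\,\bar v\,\bar x_m\;\cong\;u\,x_m\bar x_m.
\end{equation}

Let $\mc A$ and $\mc A'$ be the subcategories with the colors of $x_0$ and $x_m$. For simple $a\in\mc A$ and $a'\in\mc A'$, the objects $au$ and $ua'$ are reduced words of length at most $m$, so they are simple. By Lemma \ref{lem:goursat} and (\ref{eq:pass}), there is a simple $z'\in\mc A'$ with $zu\cong uz'$. Lemma \ref{lem:orth} gives $\langle u,zu\rangle=0$, so $z'\neq\one$.

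We claim that $zu\not\sim uz'$. Otherwise $zuz'\sim uz'z'$ would not be reduced, although it has the same colors as the reduced word $x_0ux_m$. Lemma \ref{lem:orth} now shows that $\bar z'\bar u\,zu$ is a shortest relation, and Lemma \ref{lem:rotate} finishes the proof.
\end{proof}

Applying the lemma to a rotation of the relation, or of its dual, gives two operations at each non-invertible letter $x_p$.
\begin{itemize}
\item A \textbf{forward fold} at $p$ keeps $x_{p+1},\dots,x_{p+m-1}$. It puts $\bar x_{p+j}$ in position $p-j$ for $0<j<m$, and any nontrivial simple object of $\mc C(\bar x_px_p)$ in position $p$.
\item A \textbf{backward fold} at $p$ keeps $x_{p-1},\dots,x_{p-m+1}$. It puts $\bar x_{p-j}$ in position $p+j$ for $0<j<m$, and any nontrivial simple object of $\mc C(x_p\bar x_p)$ in position $p$.
\end{itemize}
In both cases, some letter of the old color in position $p+m$ completes the word to a shortest relation.

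\begin{lem}\label{lem:mirror}
If $x_p$ is a non-invertible letter of a shortest relation, then $d(x_{p+j})=d(x_{p-j})$ for all $j$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:opposite}, we may assume $0<j<m$. After a forward fold at $p$, the opposite positions $p+j$ and $p+j-m$ hold $x_{p+j}$ and $\bar x_{p+m-j}$. Opposite letters have equal dimensions. This follows from Lemma \ref{lem:opposite}, and is trivial if all the letters are invertible. Hence $d(x_{p+j})=d(x_{p+m-j})=d(x_{p-j})$.
\end{proof}

The positions of the non-invertible letters thus form an $m$-periodic subset of $\mathbb Z$ that is symmetric about each of its points. Such a set is an arithmetic progression. After a rotation it is $s\mathbb Z$, where $m=rs$ for an integer $r$.

\begin{lem}\label{lem:fib}
If $r\ge3$, then $\mc C(\bar xx)$ and $\mc C(x\bar x)$ are Fibonacci categories for every non-invertible letter $x$ of the relation.
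\end{lem}

\begin{proof}
By rotation and duality, it suffices to treat $\mc E=\mc C(\bar x_0x_0)$. Put $d=d(x_0)>1$. Lemma \ref{lem:mirror} at position $s$ gives $d(x_{2s})=d$.

Let $z$ be any nontrivial simple object of $\mc E$, and fold forward at $0$ using $z$. Since $2s<m$, the new relation still has $x_s$ and $x_{2s}$ in positions $s$ and $2s$. Lemma \ref{lem:mirror}, applied to the new relation at position $s$, gives
\[
d(z)=d(x_{2s})=d.
\]
So all nontrivial simple objects of $\mc E$ have the same dimension $d$.

Decomposing $z\bar z$ shows that $d^2=1+kd$ for an integer $k$. Suppose $\mc E$ had a second nontrivial simple object $y$. Then $z\bar y$ would not contain $\one$, so $d^2=\ell d$ for an integer $\ell$. This would make $d$ an integer dividing $1$, which is impossible. Hence $\mc E$ has exactly two simple objects, and Proposition \ref{prop:ostrik} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
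It remains to assume $r\ge3$, show that $r=3$, and produce the stated relation.

Fold forward at $0$ and then backward at $s$. Neither fold changes the letters strictly between these positions, so $r$ and $s$ are unchanged. By Lemma \ref{lem:fib}, we obtain a shortest relation with Fibonacci letters $\rho$ and $\mu$ in positions $0$ and $s$. Let $g$ be the word of invertible letters between them, and consider the infinite periodic word
\[
\pi=\cdots\rho\,g\,\mu\,\bar g\,\rho\,g\,\mu\,\bar g\cdots
\]
with $\rho$ in position $0$. It is invariant under reflecting about any multiple of $s$ and dualizing.

Suppose a shortest relation agrees with $\pi$ in positions $0,\dots,h$, where $h<m$ is a positive multiple of $s$. Fold backward at $h$, using the Fibonacci letter that is already there. The result agrees with $\pi$ in positions $0,\dots,2h$. Starting from $h=s$ and repeating, we reach a shortest relation that agrees with $\pi$ in positions $0,\dots,m$.

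The subword $x_0\cdots x_m$ of this relation contains the dual of the complementary arc. That arc has smaller dimension, by a factor of $\varphi^2$, so the subword is not simple. Up to an invertible factor, the subword is an alternating word in the Fibonacci objects $\rho$ and $g\mu\bar g$. Proposition \ref{prop:liu} therefore shows that $(\rho g\mu\bar g)^k$ contains $\one$ for some $1\le k\le3$.

This word is reduced. Indeed, successive letters of one color in $\pi$ are at distance at most $2s$. By the symmetries of $\pi$, every subword of length $2s+1$ occurs, up to duality, within positions $0,\dots,3s$. Those positions form a reduced word because $3s\le m$. We have thus found a relation of length $2ks$. Minimality gives $k\ge r$, and so $k=r=3$.
\end{proof}

\subsection{Criteria for Freeness}

\begin{cor}\label{cor:twelve}
Let $\mc A$ and $\mc B$ be subcategories, and suppose $\mc A$ has no nontrivial invertible object. Then they are free or have a relation of length at most $12$. If $\mc A$ has no Fibonacci object, the bound improves to $8$.
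\end{cor}

\begin{proof}
Take $\Gamma$ with no edges. Every other letter of a relation lies in $\mc A$ and is non-invertible, so $s\le2$ in Theorem \ref{thm:short}. If $\mc A$ has no Fibonacci object, then also $r\le2$.
\end{proof}

The bound $12$ is attained by the third composition of $A_3$ with $A_4$ \cite{Liu15,IMP16}. The bound $8$ is attained by the wreath product in Corollary \ref{cor:indextwo}.

\begin{thm}\label{thm:criterion}
Suppose no $\mc A_i$ has a nontrivial invertible object. If there is a relation, then there are distinct colors $i$ and $j$ for which one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\mc A_i$ and $\mc A_j$ share a nontrivial simple object.
\item The colors are not adjacent, and a nontrivial subcategory of $\mc A_i$ commutes with a nontrivial subcategory of $\mc A_j$.
\item Objects of $\mc A_i$ and $\mc A_j$ form a braid pair.
\end{enumerate}
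In particular, such a family is free if and only if none of these occurs for the graph with no edges.
\end{thm}

\begin{proof}
In Theorem \ref{thm:short} we have $s=1$, so $L\in\{2,4,6\}$. If $L=2$, we are in case (i). If $L=6$, then some $(\rho\mu)^3$ is a shortest relation. Its halves are simple and dual, so we are in case (iii).

Suppose $x_0x_1x_2x_3$ is a shortest relation. Let $i$ and $j$ be the colors of $x_0$ and $x_1$, and put $\mc E=\mc C(\bar x_0x_0)$ and $\mc F=\mc C(x_1\bar x_1)$. For each nontrivial simple $t\in\mc E$, a forward fold at $0$ gives a shortest relation $t\,x_1\,\bar t'\,\bar x_1$. Since $\bar x_1tx_1$ is reduced, $i$ and $j$ are distinct and not adjacent. Now fold this relation backward at $1$. For each nontrivial simple $y\in\mc F$, we get
\begin{equation}\label{eq:half}
ty\cong y't\qquad\text{for some letter $y'$ of color $j$.}
\end{equation}

Fix a nontrivial simple $z\in\mc E$, and let $y\in\mc F$ be nontrivial and simple. Write $zy\cong y'z$. Frobenius reciprocity and the simplicity of reduced words of length $2$ give $\bar zy'\cong y\bar z$. Hence $\bar zz\,y\cong y\,\bar zz$. By Lemma \ref{lem:goursat}, every nontrivial simple $t\in\mc C(\bar zz)$ satisfies $ty\cong yt''$ for some letter $t''$ of color $i$.

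Comparing with (\ref{eq:half}) gives $yt''\cong y''t$ for a letter $y''$ of color $j$. These two words begin with the same color, so Lemma \ref{lem:orth} and (W3) force $t''=t$. Thus $\mc C(\bar zz)$ commutes with $\mc F$. Both are nontrivial because $z$ and $x_1$ are not invertible, so we are in case (ii).

For the last statement, each of the three cases directly gives a relation for the graph with no edges.
\end{proof}

\section{Sufficient Relations for Graph Products}\label{sec:sufficient}

Let $(\mc A_i)_{i\in I}$ be tensor categories and $\Gamma$ a graph on $I$. A \textbf{$\Gamma$-diagram} is a string diagram in which each strand is labeled by an object of some $\mc A_i$, and each coupon by a morphism of a single $\mc A_i$. Cups and caps denote standard solutions of the conjugate equations. Two strands may cross only if their colors are adjacent.

Reading crossings as flips, a $\Gamma$-diagram defines a morphism in the Deligne product $\boxtimes_i\mc A_i$. It is the tensor product of the morphisms drawn in the separate colors.

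\begin{defn}
Consider the category whose objects are finite sequences of colored objects and whose morphisms are the linear combinations of $\Gamma$-diagrams, evaluated in $\boxtimes_i\mc A_i$. Its completion under direct sums and subobjects is the \textbf{graph product} $\mc A_\Gamma$.
\end{defn}

The graph product is unitary, since its morphisms lie in a unitary category and are closed under adjoints. The complete graph gives the Deligne product, and the graph with no edges gives the free product.

\begin{defn}\label{def:crossings}
Suppose the $\mc A_i$ are subcategories of $\mc D$. A \textbf{system of crossings} is a family of unitaries $\sigma_{a,b}:ab\to ba$, for objects of adjacent colors, satisfying the following.
\begin{enumerate}[label=(\roman*)]
\item (\textbf{Reidemeister II}) $\sigma_{b,a}=\sigma_{a,b}^*$.
\item (\textbf{Sliding}) $\sigma_{a,b}$ is natural and multiplicative in each variable, so a strand slides past any coupon of an adjacent color.
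\item (\textbf{Reidemeister III}) The Yang--Baxter equation holds for any three mutually adjacent colors.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:sufficient}
Suppose the $\mc A_i$ generate $\mc D$, admit a system of crossings, and have no relations with respect to $\Gamma$. Then there is a unitary tensor equivalence $\mc A_\Gamma\simeq\mc D$ that restricts to the identity on each $\mc A_i$.
\end{thm}

We begin with an evaluation algorithm.

\begin{lem}\label{lem:evaluate}
Given a system of crossings, the value in $\mc D$ of a closed $\Gamma$-diagram is the product of the values of its monochromatic parts.
\end{lem}

\begin{proof}
We use induction on the number of connected monochromatic components. The \emph{filling} of a component is its union with its bounded complementary regions. Choose a component $K$ whose filling is minimal under inclusion.

A component that meets this filling without crossing $K$ lies in a bounded region of $K$, and so has a smaller filling. Hence every other component that meets the filling crosses $K$, and its color is adjacent to that of $K$. The relations of Definition \ref{def:crossings} allow $K$ to pass all the strands, coupons, and crossings in a small neighborhood of its filling. We can therefore shrink $K$ into a disk that meets nothing else, and replace it by its value.
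\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sufficient}]
Let $D_1$ and $D_2$ be diagrams with the same boundary. By Lemma \ref{lem:evaluate}, the inner product $\operatorname{tr}(D_1^*D_2)$ has the same value in $\mc D$ as in $\boxtimes_i\mc A_i$. Both inner products are positive definite. Reading a diagram in $\mc D$ therefore defines a faithful unitary tensor functor $\mc A_\Gamma\to\mc D$.

Using crossings and fusing letters of the same color, we can decompose any word into reduced words by isometries that are diagrams. Since $L=\infty$, Lemma \ref{lem:orth} shows that the morphism space between two reduced words is zero or is spanned by a composite of crossings. So the functor is full. It is essentially surjective because the $\mc A_i$ generate $\mc D$.
\end{proof}

The graph can be recovered from the graph product.

\begin{lem}\label{lem:exists}
In $\mc A_\Gamma$, the subcategories of two distinct non-adjacent colors are free.
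\end{lem}

\begin{proof}
Consider a diagram from $\one$ to a nonempty alternating word in the two colors. The components of these colors do not cross, so they induce a noncrossing partition of the boundary points. Some block is an interval, and it is a single point because the colors alternate. That component is a morphism from $\one$ to a nontrivial simple object, so the diagram is zero.
\end{proof}

\section{Necessary Relations for Simple Subcategories}\label{sec:necessary}

We now show that simple subcategories leave no room for other relations.

\begin{thm}\label{thm:necessary}
Let $\mc D$ be generated by pairwise distinct simple subcategories $(\mc A_i)_{i\in I}$, no two of which are generated by the members of a braid pair. Join distinct $i$ and $j$ by an edge of $\Gamma$ exactly when $\mc A_i$ and $\mc A_j$ commute. Then $\mc D\simeq\mc A_\Gamma$, by an equivalence that restricts to the identity on each $\mc A_i$.
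\end{thm}

The assumption on braid pairs holds automatically if at most one $\mc A_i$ is a Fibonacci category. We keep the hypotheses of the theorem for the next two lemmas.

\begin{lem}\label{lem:norel}
There are no relations with respect to $\Gamma$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:criterion}. By simplicity, case (i) would give $\mc A_i=\mc A_j$. Case (ii) would show that $\mc A_i$ commutes with $\mc A_j$ for non-adjacent colors. Case (iii) is excluded by hypothesis.
\end{proof}

So far, an edge of $\Gamma$ only says that certain objects are isomorphic. We need to choose the isomorphisms coherently.

\begin{lem}\label{lem:crossings}
There is a unique system of crossings.
\end{lem}

\begin{proof}
Fix adjacent colors $i$ and $j$. We write $a,a_1,\dots$ for simple objects of $\mc A_i$ and $b,b_1,\dots$ for simple objects of $\mc A_j$. By Lemmas \ref{lem:orth} and \ref{lem:norel}, the objects $ba$ are simple and pairwise nonisomorphic. Choose unitaries $\sigma_{a,b}:ab\to ba$, equal to the identity when $a$ or $b$ is $\one$.

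Sliding a coupon past a strand defines unitaries $\Phi_b$ on $W=\Hom(a_3,a_1a_2)$ and $T_a$ on $V=\Hom(b_3,b_1b_2)$ by
\begin{align*}
(\sigma_{a_1,b}\otimes1)(1\otimes\sigma_{a_2,b})(f\otimes1_b)&=(1_b\otimes\Phi_bf)\,\sigma_{a_3,b},\\
(1\otimes\sigma_{a,b_2})(\sigma_{a,b_1}\otimes1)(1_a\otimes h)&=(T_ah\otimes1_a)\,\sigma_{a,b_3}.
\end{align*}
We can slide $f\otimes h$ through the crossing of $a_1a_2$ with $b_1b_2$ by moving either $h$ or $f$ first. Since $\Hom(b_3a_3,b_1b_2a_1a_2)=V\otimes W$, the two computations give
\begin{equation}\label{eq:interchange}
T_{a_1}T_{a_2}\otimes\Phi_{b_3}=T_{a_3}\otimes\Phi_{b_2}\Phi_{b_1}\qquad\text{on }V\otimes W.
\end{equation}

Fix $b_1,b_2,b_3$ with $V\ne0$. By (\ref{eq:interchange}), the class of $T_a$ in the projective unitary group of $V$ is a grading of $\mc A_i$. Lemma \ref{lem:grading} shows that each $T_a$ is a scalar $t_a$. Hence
\[
\Phi_{b_2}\Phi_{b_1}=t_{a_1}t_{a_2}t_{a_3}^{-1}\,\Phi_{b_3}\qquad\text{on every }W.
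\]

Let $U$ be the product of the unitary groups of all the nonzero spaces $W$. Let $Z\subset U$ be the central subgroup of families $(\lambda_{a_1}\lambda_{a_2}\lambda_{a_3}^{-1})$, where $\lambda$ is any function into the unit circle. The last equation says that $b\mapsto\Phi_b^{-1}Z$ is a grading of $\mc A_j$. By Lemma \ref{lem:grading}, each $\Phi_b$ lies in $Z$. We can therefore multiply the $\sigma_{a,b}$ by phases so that $\Phi_b=1$ for all $b$.

Now (\ref{eq:interchange}) says that $a\mapsto T_a$ is itself a grading, so $T_a=1$. Extend $\sigma$ to nonsimple objects by naturality, and put $\sigma_{b,a}=\sigma_{a,b}^*$. The first two relations of Definition \ref{def:crossings} then hold.

For simple objects $a,b,c$ of three mutually adjacent colors, the object $abc$ is simple. The two sides of the Yang--Baxter equation thus differ by a phase. By the sliding relation this phase is a grading in $a$, so it equals $1$. Finally, two systems of crossings differ on each $ab$ by a phase that is a grading in $a$. This gives uniqueness.
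\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Lemmas \ref{lem:norel} and \ref{lem:crossings} verify the hypotheses of Theorem \ref{thm:sufficient}.
\end{proof}

By Lemma \ref{lem:exists}, every graph occurs in Theorem \ref{thm:necessary}, for any choice of simple categories.

\section{Applications}\label{sec:applications}

\subsection{Two Simple Pieces}

We return to the notation of section \ref{sec:composed}.

\begin{thm}\label{thm:compose}
Let $N\subset P\subset M$ be a composed inclusion whose pieces have simple bimodule categories $\mc A$ and $\mc B$, not both Fibonacci. If $\mc A\ne\mc B$, then the standard invariant of $N\subset M$ is the tensor product or the free product of the standard invariants of the pieces.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:necessary}. There are only two graphs on two vertices.
\end{proof}

\begin{cor}\label{cor:TL}
Fix Temperley--Lieb standard invariants with principal graphs $A_n$ and $A_m$, where $n,m\in\{4,6,8,\dots,\infty\}$ are not both $4$. Their irreducible compositions have exactly two standard invariants: the tensor product and the Fuss--Catalan planar algebra. The second occurs exactly when $\dim(N'\cap M_1)=3$.
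\end{cor}

\begin{proof}
Write $Q_1=\one\oplus y_1$ and $Q_2=\one\oplus y_2$, where each $y_k$ is the object $f^{(2)}$ of its own category. Suppose $\mc A=\mc B$. Comparing ranks gives $n=m$. If $n$ is finite, then the simple objects have distinct dimensions and $d(y_1)=d(y_2)$. If $n=\infty$, then $f^{(2)}$ is the unique nontrivial simple object of least dimension. In both cases $y_1\cong y_2$, so $N\subset M$ is reducible by (\ref{eq:dims}).

Thus Theorem \ref{thm:compose} applies to every irreducible composition. The free product of two Temperley--Lieb planar algebras is the Fuss--Catalan planar algebra \cite{BJ97}. Equation (\ref{eq:dims}) gives $\dim(N'\cap M_1)=3$ for the free product and $4$ for the tensor product.
\end{proof}

\subsection{One Simple Piece and One Group}

If $N=P^G$ for an outer action of a finite group $G$, then $\mc A=\Vect_G$. We write $\Aut_\otimes(\mc B)$ for the group of unitary tensor autoequivalences of $\mc B$, up to isomorphism.

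\begin{thm}\label{thm:group}
Let $\mc D$ be generated by $\Vect_G$ and a simple subcategory $\mc B$ that is not Fibonacci. Then $\mc D\simeq\mc B_\Gamma\rtimes G$, where $\mc B_\Gamma$ is a graph product of copies of $\mc B$. The category $\mc D$, together with its two generating subcategories, is determined by the following data:
\begin{enumerate}[label=(\roman*)]
\item a subgroup $H\le G$,
\item a homomorphism $H\to\Aut_\otimes(\mc B)$, and
\item a $G$-invariant graph $\Gamma$ on $G/H$.
\end{enumerate}
Every choice of these data occurs.
\end{thm}

\begin{proof}
Let $H$ consist of those $g\in G$ with $g\mc B\bar g=\mc B$. Conjugation gives the homomorphism in (ii). The distinct conjugates of $\mc B$ are indexed by $G/H$, and their commutation graph $\Gamma$ is $G$-invariant. By Theorem \ref{thm:necessary}, they generate $\mc B_\Gamma$.

The simple objects of $\mc B_\Gamma$ are reduced words in non-invertible letters, so none except $\one$ is invertible. Therefore $\mc D=\bigoplus_g\mc B_\Gamma\,g$, which is the crossed product for the conjugation action.

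It remains to see that the data determine this action. By Lemma \ref{lem:grading}, the identity functors of $\mc B$ and $\mc B_\Gamma$ have no nontrivial monoidal automorphisms. So an action of a group on either category is the same as a homomorphism into its group of autoequivalences. Conjugation preserves the crossings by the uniqueness in Lemma \ref{lem:crossings}. Its effect on diagrams is thus determined by its effect on the copies of $\mc B$, which is induced from (ii).

Conversely, given the data, the induced action of $G$ on $\boxtimes_{G/H}\mc B$ preserves $\Gamma$-diagrams. It therefore gives an action on $\mc B_\Gamma$. By Lemma \ref{lem:exists}, the crossed product has the prescribed graph.
\end{proof}

\begin{cor}\label{cor:indextwo}
Fix a Temperley--Lieb standard invariant with principal graph $A_n$, where $n\in\{6,8,\dots,\infty\}$. Its compositions with an index $2$ subfactor have exactly three standard invariants. The corresponding categories are
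\[
\mc B\boxtimes\Vect_{\mathbb Z/2},\qquad(\mc B\boxtimes\mc B)\rtimes\mathbb Z/2,\qquad\mc B*\Vect_{\mathbb Z/2}.
\]
\end{cor}

\begin{proof}
The category $\mc B$ is generated by the cup, cap, and trivalent vertex on $y=f^{(2)}$ \cite{MPS17}. An autoequivalence fixes $y$, which is the only simple object of its dimension, and multiplies these generators by scalars. After rescaling by an automorphism of $y$, it fixes the cup and cap and multiplies the vertex by a sign. A further rescaling by $-1$ removes the sign. So $\Aut_\otimes(\mc B)$ is trivial.

Theorem \ref{thm:group} now leaves three cases. Either $H=\mathbb Z/2$, or $H$ is trivial and $\Gamma$ has one edge, or $H$ is trivial and $\Gamma$ has no edge. Let $\alpha$ generate $\mathbb Z/2$. The word $(\alpha y)^2$ contains $\one$ only in the first case, and $(\alpha y)^4$ contains $\one$ only in the first two. Hence the dimensions (\ref{eq:dims}) for $k=2$ and $k=4$ distinguish the three standard invariants.
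\end{proof}

For $n=4$ there is one additional standard invariant \cite{Liu15}. It comes from the braid pair.

\subsection{Fusion Categories and Compact Quantum Groups}

\begin{cor}
A unitary fusion category generated by distinct simple subcategories, at most one of which is Fibonacci, is their Deligne product.
\end{cor}

\begin{proof}
Two non-adjacent colors in Theorem \ref{thm:necessary} would give infinitely many simple objects.
\end{proof}

\begin{cor}
Let $G$ and $H$ be compact quantum groups with simple representation categories, and let $G\mathbin{\hat*}H$ be their dual free product \cite{Wan95}. There is no compact quantum group strictly between $G\times H$ and $G\mathbin{\hat*}H$.
\end{cor}

\begin{proof}
Let $K$ lie between them. Then $\Rep(G)$ and $\Rep(H)$ are distinct subcategories of $\Rep(K)$, and they generate it. Neither is Fibonacci, since $\mathbb C^k\otimes\mathbb C^k\cong\mathbb C\oplus\mathbb C^k$ has no solution. By Theorem \ref{thm:necessary}, the irreducible representations of $K$ are either the products $ab$ or the alternating words.

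In the first case, restriction from $K$ to $G\times H$ preserves irreducibility and inequivalence. In the second, restriction from $G\mathbin{\hat*}H$ to $K$ does. The corresponding surjection of Hopf $*$-algebras is then injective.
\end{proof}

This applies, for example, when $G$ and $H$ are nonabelian finite simple groups, centerless compact connected simple Lie groups, or quantum permutation groups $S_n^+$ with $n\ge4$.

\end{document}
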